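\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\Dsup}[1]{\mathsf{D}_{\mathrm{qc},#1}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dR}{\mathrm{dR}}
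\newcommand{\RG}{\mathsf{R}\Gamma}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathsf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}

\title[Compact generation for higher stacks]{Higher stacks and compact generation of their derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a higher Artin stack of finite type over a field of characteristic zero, with affine stabilizers and unipotent higher homotopy groups. We give a necessary and sufficient condition for $\D(X)$ to be compactly generated. It is a condition on arcs, and it cannot be read off from the residual gerbes. For moduli of complexes, it says that no object has a non-zero direct summand that is the cone of an endomorphism.
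\end{abstract}
\maketitle

\section*{Introduction}
We answer two questions about higher Artin stacks over a field $k$ of characteristic zero:
\begin{enumerate}
\item which special stacks have a compactly generated derived category; and
\item which moduli stacks of complexes are among them.
\end{enumerate}

\subsection*{Compact generation}
Throughout, a \emph{stack} is a derived Artin $n$-stack of finite type over $k$, for some $n$ (see Section~\ref{S:prelim}). It is \emph{bounded} if its structure sheaf has only finitely many non-zero cohomology sheaves. Quasi-smooth stacks are bounded, as is the classical truncation $X_\cl$ of any stack $X$. Following To\"en \cite{Toen}, we call $X$ \emph{special} if, at every geometric point $x$, the stabilizer $G_x=\pi_1(X_\cl,x)$ is affine and the groups $\pi_i(X_\cl,x)$ are unipotent for $i\geq 2$. This class contains the $1$-stacks with affine stabilizers and the quasi-compact open substacks of moduli stacks of complexes.

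For $1$-stacks, the theory has been organized around stabilizers. A copy of $\Ga$ in a stabilizer of positive characteristic prevents compact generation \cite{HNR}, and Hall and Rydh proved that for classifying stacks nothing else does \cite[Thm.~A]{HRgroups}. Stefanich showed that the same condition decides whether $\D(X)$ is dualizable, for noetherian $1$-stacks with affine stabilizers and separated diagonal \cite{Stefanich}. In characteristic zero, compact generation has been established for stacks of s-global type \cite{HRperfect}, for stacks with affine diagonal and reductive stabilizers at closed points \cite{AHR}, and for smooth stacks with affine stabilizers \cite{DG} (see also \cite{Hall}). These results rest on the finiteness of cohomological dimension (\cite[Thm.~1.4.2]{DG}, \cite[Thm.~C]{HRgroups}), which already fails for the $2$-stack $B^2\Ga$.

For higher stacks there is a new obstruction. If $A$ is a ring and $x\colon \spec A\to X$ is a morphism, set
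\[
\fg_x=\Hom_A(x^*L_X,A[-1]),
\]
where $L_X$ is the cotangent complex. This is the module of infinitesimal automorphisms of $x$; when $A$ is a field it is $\Lie G_x$. An \emph{arc} is a morphism $x\colon \spec \kappa[[t]]\to X$, where $\kappa$ is an algebraically closed extension of $k$. Let $x_0$ be its closed point. The image in $\Lie G_{x_0}$ of a torsion element of $\fg_x$ will be called an \emph{evanescent automorphism} of $X$. Extending the terminology of \cite{DG}, we say that $X$ is \emph{safe} if it is special and the identity component of every $G_x$ is unipotent.

\begin{maintheorem}\label{MT:main}
Let $X$ be a special stack over a field of characteristic zero. The following are equivalent:
\begin{enumerate}
\item\label{A:nil} every evanescent automorphism of $X$ is nilpotent;
\item\label{A:cover} there is a proper, representable and surjective morphism $[Y/\GL_N]\to X$, where $Y$ is smooth and safe;
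\item\label{A:prod} there is an integer $d$ such that every product of objects of $\D^{\leq 0}(X)$ lies in $\D^{\leq d}(X)$;
\item\label{A:dual} $\D(X)$ is dualizable;
\item\label{A:cg} $\D(X_\cl)$ is compactly generated.
\end{enumerate}
If $X$ is bounded, then these conditions hold if and only if $\D(X)$ is compactly generated. In that case, for every closed subset $Z\subseteq |X|$, the category $\Dsup{Z}(X)$ of complexes supported on $Z$ is generated by objects that are compact in $\D(X)$.
\end{maintheorem}

In particular, condition \eqref{A:nil} gives the K\"unneth formula $\D(X)\otimes_k \D(X')\simeq \D(X\times X')$ for every prestack $X'$ \cite[Ch.~3, Prop.~3.1.7]{GRbook}.

If $X$ is a $1$-stack, then $\fg_x=\Hom(\cH^1(x^*L_X),\kappa[[t]])$ is torsion-free and \eqref{A:nil} is automatic. So Theorem~\ref{MT:main} includes compact generation for bounded $1$-stacks with affine stabilizers, which was left open in \cite{DG}. The obstruction first occurs for smooth $2$-stacks. The unipotence of the higher homotopy groups cannot be dropped from Theorem~\ref{MT:main} (Remark~\ref{R:nonspecial}). We do not know whether boundedness can be dropped from its last two assertions.

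The obstruction is invisible on residual gerbes, and even on their formal neighborhoods.

\begin{maintheorem}\label{MT:local}
Let $X$ be a bounded special stack and let $Z\subseteq |X|$ be a non-empty closed subset. Then there is an open substack $U\subseteq X$ meeting $Z$ such that $\Dsup{Z\cap U}(U)$ is generated by objects that are compact in $\D(U)$.
\end{maintheorem}

Efimov proved that a dualizable extension of compactly generated categories is compactly generated \cite{Efimov}. Stefanich combined this with noetherian induction to treat ind-coherent sheaves on $1$-stacks. He also pointed out that the passage from a closed substack to its formal completion is the step that is missing for quasi-coherent sheaves \cite[\S1]{Stefanich}. Theorem~\ref{MT:local} supplies this step.

\subsection*{Moduli of complexes}
Let $\Lambda$ be a smooth and proper dg-algebra over $k$, and let $\mathcal{M}$ be the moduli stack of perfect $\Lambda$-modules constructed by To\"en and Vaqui\'e \cite{TVa}. The basic example is the moduli of perfect complexes on a smooth and proper variety.

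\begin{maintheorem}\label{MT:moduli}
Let $X\subseteq \mathcal{M}$ be a quasi-compact open substack. The following are equivalent:
\begin{enumerate}
\item $\D(X)$ is dualizable;
\item $\D(X_\cl)$ is compactly generated;
\item\label{C:cone} no geometric point of $X$ has a non-zero direct summand that is the cone of an endomorphism of a perfect module.
\end{enumerate}
If $X$ is bounded, then they hold if and only if $\D(X)$ is compactly generated.
\end{maintheorem}

Condition \eqref{C:cone} holds if the objects parameterized by $X$ are indecomposable with non-zero class in $K_0$, whatever their negative self-extensions. It fails as soon as $X$ contains an object $E\oplus N\oplus N[1]$ with $N\neq 0$. For $\Lambda=k$, the two points $0$ and $k\oplus k[1]$ form an open substack of $\mathcal{M}$. This is a smooth $2$-stack whose derived category is not even dualizable, although those of its two residual gerbes are compactly generated.

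\section{Gerbes and concentrated morphisms}\label{S:prelim}
We work with prestacks on derived affine $k$-schemes, as in \cite{GRbook,TVe}. Fiber products and functors are derived, and complexes are graded cohomologically. For a prestack $X$, the category $\D(X)$ is the limit of the $\D(T)$ over all affine $T\to X$, and $\D^{\leq 0}(X)$ consists of the objects that are connective on every such $T$. A \emph{cover} is a morphism that has sections \'etale-locally on every affine scheme over its target. The category $\D$ satisfies descent along covers.

By a \emph{stack} we mean an $n$-geometric stack, for some $n$, that is locally almost of finite type and is quasi-compact with quasi-compact iterated diagonals. Affine schemes are $(-1)$-geometric. An \emph{atlas} is a smooth cover by an affine scheme. We will also use stacks over $k[[t]]$, whose cotangent complexes are taken relative to $k[[t]]$.

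The following facts about a stack $X$ are standard.
\begin{itemize}
\item The $t$-structure on $\D(X)$ is left and right complete. Its heart is that of $\D(X_\cl)$, and every object of the heart is the union of its coherent subsheaves (argue as in \cite[Prop.~15.4]{LMB}).
\item On $\D^{\geq 0}(X)$, direct images along morphisms of stacks commute with flat base change and filtered colimits. If $F$ is coherent, then $\RHom(F,-)$ commutes with filtered colimits in $\D^{\geq 0}(X)$. These follow by induction on $n$, using the \v{C}ech nerve of an atlas.
\end{itemize}

\begin{definition}
A morphism is a \emph{unipotent tower of level $\geq j$} if it is a finite composition of morphisms that are, locally on the target, of the form $B^i\Ga^r\times T\to T$ with $i\geq j$. When $j=0$ we omit the level.
\end{definition}

If $j\geq 1$, then a section of a unipotent tower $E=E_m\to\dots\to E_0=T$ of level $\geq j$ is a unipotent tower of level $\geq j-1$. Indeed, it is the composition of the morphisms $E\times_{E_l}T\to E\times_{E_{l-1}}T$, and each of these is locally a base change of some $T\to B^i\Ga^r\times T$.

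\begin{lemma}\label{L:gerbe}
Let $Z$ be a non-empty reduced special stack over a field of characteristic zero. After replacing $Z$ with a non-empty open substack, there exist:
\begin{enumerate}
\item a smooth homeomorphism $Z\to M$ to a smooth integral affine scheme;
\item a finite \'etale cover $S\to M$, with $S$ integral, and a section of $Z_S\to S$; and
\item a closed smooth subgroup $G\subseteq \GL_{r,S}$ and a tower $Z_S=Z_n\to\dots\to Z_1=B_SG$ of pointed $S$-stacks, in which $Z_i\to Z_{i-1}$ is a torsor under $B^iV_i$ for a vector bundle $V_i$ on $B_SG$.
\end{enumerate}
We may arrange that $S\to Z$ lifts to a given atlas. If $Z$ is safe, we may arrange that $G$ is an extension of a finite \'etale group scheme by a successive extension $G^0$ of vector groups.
\end{lemma}
\begin{proof}
By \cite[\S\S2.2--2.3]{Toen}, we may assume that $Z$ is a total gerbe. This means that the sheaf $M=\pi_0(Z)$ is an algebraic space, that $Z\to M$ is flat, and that the other homotopy sheaves are flat group algebraic spaces of finite type. In characteristic zero these groups are smooth, so $Z\to M$ is smooth. Shrink $M$ until it is a smooth integral affine scheme and the atlas has a section over a connected finite \'etale cover $S$. Now take the Postnikov tower of $Z_S$. The remaining assertions hold over the generic point of $S$, where commutative unipotent groups are vector groups, and they spread out.
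\end{proof}

In particular, let $x$ be a rational point of a special stack over a field, and let $Z$ be its reduced closure. Then $x$ is a smooth morphism to $Z$. Its image is the \emph{residual gerbe}, which is a tower as above over $BG_x$.

\begin{definition}
A morphism of prestacks $f\colon Y\to X$ is \emph{concentrated} if there is an integer $d$ such that, for every affine $T\to X$, the functor $\RG(Y_T,-)$ preserves coproducts and sends $\D^{\leq 0}(Y_T)$ into degrees $\leq d$.
\end{definition}

This adapts a notion from \cite[\S2]{HRperfect}. The functor $\RG(Y_T,-)$ then commutes with tensor products by $\Orb(T)$-modules. It follows that $f_*$ commutes with base change and coproducts, satisfies the projection formula, and sends $\D^{\leq 0}$ to $\D^{\leq d}$. Hence $f^*$ preserves compact objects. Concentrated morphisms are stable under composition and base change, and by flat descent the property can be checked on a cover of the target. Affine morphisms and representable morphisms of stacks are concentrated.

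\begin{lemma}\label{L:glue}
Let $f\colon Y\to X$ be a morphism of prestacks and let $E\in\D(Y)$. Let $(X_i)$ be a diagram of prestacks over $X$ with affine transition maps, and let $f_i\colon Y_i\to X_i$ and $E_i$ be the pull-backs of $f$ and $E$. Assume that $\D(X)=\varprojlim \D(X_i)$ and $\D(Y)=\varprojlim\D(Y_i)$. If every functor $\RHom(E_i,f_i^*-)$ preserves products, then $\RHom(E,f^*-)$ is corepresentable.
\end{lemma}
\begin{proof}
By the adjoint functor theorem, $\RHom(E_i,f_i^*-)$ is corepresented by some $P_i$. For a transition map $h\colon X_j\to X_i$, affine base change gives
\[
\RHom(h^*P_i,N)=\RHom(E_i,f_i^*h_*N)=\RHom(E_j,f_j^*N).
\]
So the canonical maps $P_j\to h^*P_i$ are isomorphisms, and the $P_i$ define an object $P\in\D(X)$. Passing to the limit over $i$ gives $\RHom(P,-)=\RHom(E,f^*-)$.
\end{proof}

\section{Compact objects along a stratum}\label{S:local}
In this section we prove Theorem~\ref{MT:local}. On a scheme, one would use Koszul complexes. On a stack, the obstructions to choosing them equivariantly are cohomology classes of degree at least two. We kill these by enlarging the unipotent radical of the stabilizer.

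Let $X$ and $Z$ be as in Theorem~\ref{MT:local}, and give $Z$ its reduced structure. Fix an atlas $\spec A\to X$ and an integer $b$ such that $\pi_iA=0$ for $i>b$. After removing a proper closed subset of $Z$ from $X$, we may assume that $Z$ is as in Lemma~\ref{L:gerbe} and that $S\to Z$ lifts to $\spec A$.

To \emph{shrink} means to remove a proper closed subset from $M$, and its preimage from $S$, $Z$ and $X$. We will do this finitely many times. Any given coherent sheaf on $B_SG$ becomes locally free after shrinking. An \emph{enlargement} of a smooth affine $S$-group $H$ is a homomorphism $H'\to H$ that is a finite composition of surjections whose kernels are vector groups. Then $B_SH'\to B_SH$ is a unipotent tower of level $\geq 1$.

\begin{lemma}\label{L:kill}
Let $H$ be a smooth affine $S$-group, let $N\in \D^{\leq 0}(B_SH)$ be bounded with coherent cohomology, and let $\alpha\in H^2(B_SH,N)$. After shrinking, $\alpha$ vanishes on $B_SH'$ for some enlargement $H'$.
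\end{lemma}
\begin{proof}
By induction on the length of $N$, it suffices to treat a class $\alpha\in H^i(B_SH,F)$, where $F$ is a coherent sheaf and $i\geq 2$. The representation $F$ embeds in the acyclic representation $F\otimes\Orb_H$, which is a union of coherent subrepresentations. So $\alpha$ vanishes in $H^i(B_SH,F')$ for some coherent $F'\supseteq F$, and hence comes from $H^{i-1}(B_SH,F'/F)$. This reduces us to $i=2$. Shrink so that $F$ is locally free. A Hochschild $2$-cocycle representing $\alpha$ defines an extension $H'$ of $H$ by $F$, on which the cocycle becomes a coboundary.
\end{proof}

\begin{proposition}\label{P:thicken}
After shrinking, there are an enlargement $G'$ of $G$, with classifying stack $\cB=B_SG'$, and morphisms of stacks $f\colon W\to X$ and $r\colon W\to \cB$ such that:
\begin{enumerate}
\item $r$ is affine and identifies $W_\cl$ with $\cB$;
\item $f|_{\cB}$ is a unipotent tower $\cB\to Z_S$ of level $\geq 1$, followed by $Z_S\to X$; and
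\item $f$ has finite Tor-dimension.
\end{enumerate}
\end{proposition}
\begin{proof}
The obstruction to lifting a morphism $\cB\to Z_{i-1}$ to $Z_i$ lies in $H^{i+1}(\cB,V_i)$. By Lemma~\ref{L:kill}, there is an enlargement for which $\cB\to B_SG$ lifts to $Z_S$. The lift factors as $\cB\to \cB\times_{B_SG}Z_S\to Z_S$. The first map is a section of a unipotent tower of level $\geq 2$, and the second is a unipotent tower of level $\geq 1$. This gives (2), which persists under further enlargements. Since $S$ is affine, $S\to\cB\to Z_S$ is isomorphic to the original section.

We construct $W$ through its Postnikov tower, starting with the graph $W_0=\cB\to X\times\cB$. Suppose that we have a stack $W_m\to X\times\cB$ that is affine over $\cB$, has classical truncation $W_0$, and has $m$-truncated structure sheaf. Put $L_m=L_{W_m/X\times\cB}|_{\cB}$, and suppose that
\begin{equation}\label{E:induction}
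\tau^{\geq -1}L_m\simeq\tau^{\geq -1}L_0\quad\text{and}\quad \cH^{-j}(L_m)=0 \text{ for } 2\leq j\leq m+1.
\end{equation}
All of this is preserved by base change along an enlargement. Let $N=\cH^{-m-2}(L_m)$. Shrink so that $N$ and the cohomology sheaves of $\tau^{\geq -1}L_m$ are locally free. The triangle $N[m+2]\to\tau^{\geq -m-2}L_m\to\tau^{\geq -1}L_m$ is classified by an element of
\[
H^2\bigl(\cB,(\tau^{\geq -1}L_m)^\vee\otimes N[m+1]\bigr).
\]
The coefficients lie in degrees $\leq -m$, so the triangle splits after an enlargement (Lemma~\ref{L:kill}). We obtain a map $\eta\colon L_m\to N[m+2]$ that is the identity on $\cH^{-m-2}$. It defines a square-zero extension $W_m\to W_{m+1}$ by $N[m+1]$ over $X\times\cB$ (\cite[\S7.4.1]{HA}, \cite[\S1.4]{TVe}), and $W_{m+1}$ is again affine over $\cB$.

Let $Q=L_{W_m/W_{m+1}}|_{\cB}$. By \cite[Thm.~7.4.3.12]{HA}, the natural map
\[
\Orb_{\cB}\otimes_{\Orb_{W_{m+1}}}N[m+2]\to Q
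\]
is an isomorphism in degrees $\geq -2m-3$. Now $N$ is locally free on $\cB$, and $\pi_1(\pi_0C\otimes_C\pi_0C)=0$ for every connective ring $C$. Hence $\tau^{\geq -m-3}Q=N[m+2]$, and $L_m\to Q$ induces $\eta$. The triangle $L_{m+1}\to L_m\to Q$ now gives \eqref{E:induction} for $m+1$.

It remains to see that the process stops. Shrink at the outset so that $\Omega_{\pi_0A/k}\otimes_{\pi_0A}\Orb(S)$ (underived) is free, of rank $e$ say. We claim that $W=W_m$ satisfies (3) when $m=b+e$.

Write $W\times_{\cB}S=\spec C$. This is an atlas of $W$, and $\pi_0C=\Orb(S)$. By smoothness, the lift $S\to\spec A$ extends to $\spec C$. We obtain a map $A'=A\otimes_k\Orb(S)\to C$ that is surjective on $\pi_0$. Let $L'=L_{C/A'}\otimes_C\pi_0C$. In the triangle
\[
L_{\spec A/X}|_S\to L_m|_S\to L',
\]
the first term lies in degrees $\geq 0$. So \eqref{E:induction} shows that $\cH^{-j}(L')=0$ for $2\leq j\leq m+1$, and that $\cH^{-1}(L')$ is the same as for $m=0$, that is, free of rank $e$.

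If $J$ is the fiber of $A'\to C$, then $\cH^{-1}(L')=\pi_0(J\otimes_{A'}C)$. Choose $a_1,\dots,a_e\in\pi_0J$ lifting a basis. By Nakayama's lemma, they generate $\pi_0J$ after we localize $A'$ around $S$. Let $C'$ be the Koszul algebra over $A'$ on these elements. The induced map $C'\to C$ is an isomorphism on $\pi_0$, and $L_{C/C'}$ lies in degrees $\leq -m-2$. Hence $\pi_jC'=\pi_jC$ for $j\leq m$ \cite[Cor.~7.4.3.2]{HA}. Both rings are $(b+e)$-truncated, so $C'=C$. Thus $C$ has finite Tor-dimension over $A$, which proves (3).
\end{proof}

\begin{lemma}\label{L:corep}
If $E\in\D(W)$ is perfect, then the functor $\RHom(E,f^*-)$ on $\D(X)$ is corepresentable.
\end{lemma}
\begin{proof}
Let $T\to X$ be smooth with $T$ affine, and let $A_0=\pi_0\Orb(T)$. By Lemma~\ref{L:glue}, it suffices to prove that $\Phi=\RHom(E_T,f_T^*-)$ preserves products. Since $f$ has finite Tor-dimension, $\Phi$ sends $\D^{\geq 0}(T)$ into degrees $\geq -c$ for some $c$, and it commutes with filtered colimits in $\D^{\geq 0}(T)$. By left completeness, $\Phi(N)=\varprojlim_j\Phi(\tau^{\geq -j}N)$.

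If $N$ is a finite $A_0$-module, then so is every $H^i\Phi(N)$. To see this, it is enough by Proposition~\ref{P:thicken}(1)--(2) to know that the higher direct images of a coherent sheaf $F$ along $B^i\Ga^r\times T'\to T'$ are coherent, for $i\geq 1$ and $T'$ a noetherian scheme. For $i=1$ they are computed by a Koszul complex on $F$. For $i\geq 2$, the sheaf $F$ is pulled back from $T'$, and its direct image is $F\otimes\Sym(k^r[-i])$.

For a family $(N_\alpha)$, let $\delta(N_\alpha)$ be the cone of $\Phi(\prod N_\alpha)\to\prod\Phi(N_\alpha)$. First suppose that $N_\alpha=N\otimes_{A_0}F_\alpha$, with $N$ finite and every $F_\alpha$ flat. By Lazard's theorem, $H^i\Phi(N\otimes F)=H^i\Phi(N)\otimes F$ for every flat $F$. Products of flat modules are flat, and tensoring with a finite module preserves products. Hence $\delta=0$ for such a family.

Next let $\omega$ be a dualizing complex for $A_0$, represented by a bounded complex of injectives. If $I$ is an injective module, then $I\simeq\omega\otimes\Hom(\omega,I)$, and the terms of $\Hom(\omega,I)$ are flat. So a family of injective modules is a finite extension of shifts of families of the previous kind, and again $\delta=0$.

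Finally, $\delta$ lies in degrees $\geq j-c-1$ when all the $N_\alpha$ lie in degrees $\geq j$. Using injective resolutions, we deduce that $\delta=0$ for families of $A_0$-modules, and then for all uniformly bounded below families. The general case follows by taking the limit over $\tau^{\geq -j}$, which commutes with products in $\D(T)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT:local}]
We take for $U$ the stack $X$ that remains after shrinking. The $1$-stack $\cB$ is smooth with affine diagonal, so its perfect complexes are compact and generate $\D(\cB)$ \cite[Thm.~A]{Hall}. For each perfect $V$ on $\cB$, Lemma~\ref{L:corep} gives $P_V\in\D(X)$ with
\[
\RHom(P_V,N)=\RHom(V,r_*f^*N).
\]
The right side preserves coproducts, so $P_V$ is compact. It vanishes when $N$ is pushed forward from $X\setminus Z$, so $P_V$ is supported on $Z$.

Suppose that $N\in\Dsup{Z}(X)$ is right orthogonal to every $P_V$. Then $f^*N=0$, since $r$ is affine. As $\cB\to Z$ is a cover, $N\otimes\Orb_Z=0$. On an atlas of $X$, consider a Koszul complex on generators of the ideal of $Z$. It is bounded, coherent and supported on $Z$, so it is a finite extension of shifts of $\Orb_Z$-modules. Its tensor product with $N$ therefore vanishes. Since $N$ is supported on $Z$, this forces $N=0$.
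\end{proof}

The next result follows from Theorem~\ref{MT:local} by Efimov's theorem on extensions \cite{Efimov}. We include the argument in order to keep track of supports.

\begin{corollary}\label{C:dual-cg}
Let $X$ be a bounded special stack such that $\D(X)$ is dualizable. Then for every closed $Z\subseteq|X|$, the category $\Dsup{Z}(X)$ is generated by objects that are compact in $\D(X)$.
\end{corollary}
\begin{proof}
Assume that $Z\neq\emptyset$. By Theorem~\ref{MT:local} and its proof, there is a closed subset $Z'\subsetneq Z$ such that the assertion holds for $Z\cap U$ in $U=X\setminus Z'$. By noetherian induction, it holds for $Z'$ in $X$. So it suffices to extend $P\oplus P[1]$ to a compact object of $\D(X)$, for every compact $P\in\D(U)$.

A dualizable category embeds fully faithfully in a compactly generated one, by a functor with a right adjoint that preserves coproducts \cite{Efimov}. Choose such an embedding $\D(X)\subseteq\mathcal{E}$. It preserves compact objects, so $\mathcal{S}=\Dsup{Z'}(X)$ is generated by compact objects of $\mathcal{E}$. Identify $\mathcal{E}/\mathcal{S}$ with $\mathcal{S}^\perp$, and $\D(U)$ with $\mathcal{S}^\perp\cap\D(X)$. The right adjoint preserves $\mathcal{S}^\perp$, so $P$ is compact in $\mathcal{E}/\mathcal{S}$. By the localization theorem \cite[Thm.~2.1]{Neeman}, there is a triangle $Q'\to Q\to P\oplus P[1]$ with $Q'\in\mathcal{S}$ and $Q$ compact in $\mathcal{E}$. Then $Q$ lies in $\D(X)$ and is the required extension.
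\end{proof}

\section{Cohomological dimension of products}\label{S:products}
We say that a prestack \emph{has bounded products} if it satisfies condition \eqref{A:prod} of Theorem~\ref{MT:main}. In this section we prove the following.

\begin{theorem}\label{T:safe}
A smooth safe stack has bounded products.
\end{theorem}

For $1$-stacks, Hall \cite{Hall} bounds products by showing that an atlas is descendable in the sense of Mathew \cite{Mathew}. This fails for $B^2\Ga$. We use the formal completion of the stack along an atlas instead.

\begin{lemma}\label{L:descent}
Let $f_i\colon Y_i\to X$ be concentrated morphisms from prestacks with bounded products. If $\Orb_X$ lies in the thick subcategory generated by the $f_{i*}\D^-(Y_i)$, then $X$ has bounded products.
\end{lemma}
\begin{proof}
Consider the objects $E\in\D(X)$ for which there is a $d$ such that $\prod(E\otimes N_\alpha)\in\D^{\leq d}(X)$ for all families $N_\alpha\in\D^{\leq 0}(X)$. They form a thick subcategory. It contains $f_{i*}E'$ for $E'\in\D^-(Y_i)$, because
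\[
\textstyle\prod(f_{i*}E'\otimes N_\alpha)=f_{i*}\prod(E'\otimes f_i^*N_\alpha).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:safe}]
Let $U\to X$ be an atlas, and factor it as $U\xrightarrow{e}X^\wedge_U\xrightarrow{q}X$ (Appendix~\ref{A:dR}). The morphism $e$ is a cover and $e^*$ preserves products (Proposition~\ref{P:formal}). Since $U$ is affine, $X^\wedge_U$ has bounded products.

The morphism $q$ is a base change of $U_\dR\to X_\dR$. Let $I$ be the fiber of $\Orb_X\to q_*\Orb$. By Proposition~\ref{P:dR}, $q$ is concentrated and $I^{\otimes m}\to\Orb_X$ is zero for some $m$. Thus $\Orb_X$ is a direct summand of the cone of this map. The cone is a finite extension of the objects $q_*q^*I^{\otimes j}$ with $j<m$, and $I$ is bounded above. Now apply Lemma~\ref{L:descent}.
\end{proof}

\begin{lemma}\label{L:AB6}
Let $X$ be a stack.
\begin{enumerate}
\item If $X_\cl$ has bounded products, then so has $X$.
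\item If $X$ has bounded products, then $\D(X)$ is dualizable.
\item If $\D(X)$ is dualizable, then so is $\D(X_\cl)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Direct image along $X_\cl\to X$ is $t$-exact and conservative, and it preserves limits and colimits. So in (1), products of objects of the heart lie in $\D^{\leq d}(X)$ for some $d$. If $N_\alpha\in\D^{\leq 0}(X)$, then $\prod N_\alpha$ is the limit of the tower $\prod\tau^{\geq -j}N_\alpha$. Its terms lie in $\D^{\leq d}$ and its successive fibers lie in $\D^{\leq d-j}$. By left completeness, the limit lies in $\D^{\leq d}$.

By a criterion of Clausen and Scholze (see \cite{Efimov}), a presentable stable category is dualizable if and only if it satisfies Grothendieck's axiom AB6. That is, for every family of filtered diagrams $(N_{\alpha,i})_{i\in I_\alpha}$, the map
\[
\varinjlim_{(i_\alpha)\in\prod I_\alpha}\ \prod_\alpha N_{\alpha,i_\alpha}\to\prod_\alpha\ \varinjlim_{i\in I_\alpha}N_{\alpha,i}
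\]
is an isomorphism. This gives (3). For (2), the $m$th cohomology sheaves of both sides are unchanged if we apply $\tau^{\geq m-d}$ to every $N_{\alpha,i}$. So we may assume that these objects are uniformly bounded below. The functors $\RHom(F,-)$, for $F$ coherent, then commute with the products and colimits involved, and they are jointly conservative on $\D^+(X)$. We conclude by AB6 for complexes of vector spaces.
\end{proof}

\section{Evanescent automorphisms and compact generation}\label{S:main}
In this section we prove Theorem~\ref{MT:main}. Note that if $X'\to X$ is representable and $X$ is special, then $X'$ is special: the stabilizers of $X'$ are closed subgroups of those of $X$, and the higher homotopy groups agree.

\begin{lemma}\label{L:torsion}
Let $X'\to X$ be a representable morphism of stacks, and let $x'$ be an arc in $X'$ with image $x$. Then $\fg_{x'}\to\fg_x$ is an isomorphism on torsion submodules.
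\end{lemma}
\begin{proof}
Let $L=x'^*L_{X'/X}$ and $R=\kappa[[t]]$. There is an exact sequence
\[
\Hom(L,R[-1])\to\fg_{x'}\to\fg_x\to\Hom(L,R).
\]
Since $L$ lies in degrees $\leq 0$, the first term vanishes and the last is torsion-free.
\end{proof}

Thus condition \eqref{A:nil} of Theorem~\ref{MT:main} passes from $X$ to $X'$.

\begin{proposition}\label{P:resolve}
Let $X$ be an integral special stack whose evanescent automorphisms are nilpotent. Then there is a proper, representable and birational morphism $\widetilde{X}\to X$ such that $\widetilde{X}$ is smooth and carries a vector bundle whose frame bundle is safe.
\end{proposition}
\begin{proof}
Let $X^\circ\subseteq X$ be a dense open substack as in Lemma~\ref{L:gerbe}. Push the standard representation of $G$ forward along the finite \'etale cover $X^\circ_S\to X^\circ$. This gives a vector bundle on $X^\circ$, of rank $r$ say, on which all stabilizers act faithfully. Extend it to a coherent sheaf $F$ on $X$, and take the reduced closure of $X^\circ$ in the Grassmannian of rank $r$ quotients of $F$.

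Resolution of singularities and principalization are given by sequences of blow-ups that commute with smooth morphisms \cite[Thms.~3.35, 3.36]{Kollar}. Their centers therefore descend from an atlas. Applying them to this closure, we obtain $\widetilde{X}\to X$, an isomorphism over $X^\circ$, such that $\widetilde{X}$ is smooth and $\widetilde{X}\setminus X^\circ$ is a union of smooth divisors $D_1,\dots,D_m$ meeting transversally. Let $E$ be the tautological quotient bundle.

Let $Y\to\widetilde{X}$ be the $\GL_r\times\Gm^m$-torsor of trivializations of $E$ and of the $\Orb(D_i)$. The equations of the $D_i$ define a smooth morphism $Y\to\A^m$, and the stabilizers of $Y$ are trivial over $\Gm^m\subseteq\A^m$. The frame bundle of $E\oplus\bigoplus\Orb(D_i)$ has the same stabilizers as $Y$, so it suffices to show that $Y$ is safe.

Suppose not. Then $G_y$ contains $\Gm$ for some geometric point $y\colon\spec\kappa\to Y$. As $B\Gm$ has no higher cohomology, $B\Gm\to BG_y$ lifts through the Postnikov tower of the residual gerbe. We obtain $\lambda_1\colon B_\kappa\Gm\to Y$, lying over a point $a\in\A^m(\kappa)$.

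Let $R_s=\kappa[t]/(t^s)$. We extend $\lambda_1$ to compatible morphisms $\lambda_s\colon B_{R_s}\Gm\to Y$ lying over the arc $a+(t,\dots,t)$. The obstruction at each step lies in $H^1(B_\kappa\Gm,\lambda_1^*L_{Y/\A^m}^\vee)$. This group vanishes, because $L_{Y/\A^m}^\vee$ lies in degrees $\leq 0$ by smoothness.

Lifting the underlying points of $Y(R_s)$ successively to an atlas, we see that they come from an arc $x$ in $Y$. The derivatives of the $\lambda_s$ define an element
\[
\xi\in\varprojlim_s\Hom(x^*L_Y,R_s[-1])=\fg_x.
\]
The generic point of $x$ lies over $\Gm^m$, so its stabilizer is trivial and $\fg_x$ is a torsion module. But $\xi$ specializes to a generator of $\Lie\Gm\subseteq\Lie G_y$, which is not nilpotent. This contradicts Lemma~\ref{L:torsion}.
\end{proof}

We turn to the converse. In the next two statements $k$ is algebraically closed, $R=k[[t]]$, $K=k((t))$ and $S=\spec R$. Subscripts $0$ and $K$ denote the special and generic fibers. The first is a variant of N\'eron smoothening \cite[Ch.~3]{BLR}; termination is proved by Zariski's argument for divisorial valuations.

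\begin{lemma}\label{L:neron}
Let $X$ be a classical special stack over $R$. Every section $x\colon S\to X$ factors as $S\xrightarrow{y}Y\to X$, where $Y\to X$ is a representable morphism of stacks over $R$, the morphism $y$ is smooth and surjective, $G_{y_K}$ is trivial, and $G_{y_0}$ is connected.
\end{lemma}
\begin{proof}
The constructions in this proof are underived. A faithful representation of $G_{x_K}$ is a sheaf on the residual gerbe of $x_K$; extend it to a coherent sheaf $F$ on $X$. Choose $r$ maps $x^*F\to R$ that form a basis of $(x_K^*F)^\vee$. They lift $x$ to $\spec_X\Sym(F^{\oplus r})$, where its generic stabilizer is trivial. Replace $X$ by the reduced closure of this lift. Then $X$ is reduced and flat over $R$, the morphism $x_K$ is smooth, and $G_{x_K}$ is trivial.

Put $X^{(0)}=X$. Let $Z^{(j)}\subseteq X^{(j)}$ be the reduced closure of $x_0$, with ideal $I_j$, and let $X^{(j+1)}=\spec\Orb_{X^{(j)}}[I_j/t]$ be the dilatation. It is flat over $R$, it has the same generic fiber, and $x$ lifts to it uniquely. We claim that $x\colon S\to X^{(j)}$ is smooth for large $j$.

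Let $U\to X$ be an atlas. Choose a smooth morphism $V\to U\times_XS$ from an integral affine scheme whose special fiber $V_0$ is integral. Let $v$ be the valuation of $K(V)$ defined by $V_0$. There are compatible maps $V\to U\times_XX^{(j)}$. Let $(O_j,\mathfrak{m}_j)$ be the local ring of the target at the image of the generic point of $V_0$.

Since $V_0\to U\times_XZ^{(j)}$ is smooth, this image is a generic point of the reduced scheme $U\times_XZ^{(j)}$. So $I_jO_j=\mathfrak{m}_j$, and $O_{j+1}$ is a localization of $O_j[\mathfrak{m}_j/t]$. Consequently,
\begin{equation}\label{E:unit}
\text{if $g\in O_0$ and $v(g)=l<\infty$, then $g\in t^lO_j^\times$ for all $j\geq l$.}
\end{equation}
Since $V_K\to U$ is smooth, the kernel $\mathfrak{p}$ of $O_0\to K(V)$ is a minimal prime. As $O_0$ is reduced, $g\mathfrak{p}=0$ for some $g\notin\mathfrak{p}$. By \eqref{E:unit} and flatness, $\mathfrak{p}O_j=0$ for large $j$. So $O_j$ is then a subring of the fraction field $L$ of $O_0/\mathfrak{p}$. By \eqref{E:unit} again, the union of these rings is the valuation ring $O$ of $v$ on $L$.

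In an extension of valued fields, the residual transcendence degree is at most the transcendence degree. Equality holds for $K(V)/K$, hence also for $L/K$. Lift a transcendence basis of the residue field of $O$ to $a_1,\dots,a_d\in O$. Then $O$ is a localization of the normalization of $R[a_1,\dots,a_d]_{(t)}$ in the finite separable extension $L$. So $O$ is essentially of finite type over $R$, and $O=O_j$ for large $j$.

For such $j$, the ring $O_j$ is a discrete valuation ring with uniformizer $t$. As the residue characteristic is zero, $V\to U\times_XX^{(j)}$ is smooth at the generic point of $V_0$. Hence $x\colon S\to X^{(j)}$ is smooth at the closed point of $S$, and the claim follows.

The image of $x$ is now an open substack $B\mathcal{G}$ of $X^{(j)}$, where $\mathcal{G}=S\times_{X^{(j)}}S$ is a smooth group stack. Remove the non-identity components of $\mathcal{G}_0$ to obtain an open subgroup $\mathcal{G}'\subseteq\mathcal{G}$, and take $Y=B\mathcal{G}'$.
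\end{proof}

\begin{proposition}\label{P:nocompact}
Let $Y$ be a special stack over $R$ with a smooth and surjective section $y$. Assume that $G_{y_K}$ is trivial and that $G=G_{y_0}$ is connected and not unipotent. Then $\RHom(P,\Orb_Y[1/t])=0$ for every compact $P\in\D(Y)$.
\end{proposition}
\begin{proof}
Factor $y$ as $S\xrightarrow{e}Y^\wedge_S\xrightarrow{q}Y$, and let $\mathcal{A}=q_*\Orb$. By Proposition~\ref{P:dR}(2), $y_\dR$ and its base change $q$ are concentrated. Write $\widehat{N}=\varprojlim_sN/t^s$ for the $t$-adic completion, formed in $\D(Y)$. We establish three properties of $\mathcal{A}$.

(a) \emph{The map $\Orb_Y[1/t]\to\mathcal{A}[1/t]$ is an isomorphism.} Indeed, $Y_K$ is a unipotent tower of level $\geq 2$ over $K$. So its section $y_K$ is a unipotent tower, and Proposition~\ref{P:dR}(1) applies.

(b) \emph{$\mathcal{A}$ is complete.} The functor $e^*$ is conservative and preserves limits (Proposition~\ref{P:formal}). Since $R$ is complete, so is the structure sheaf of $Y^\wedge_S$. Finally, $q_*$ preserves limits.

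(c) \emph{$\mathcal{A}$ has a finite increasing filtration with graded pieces $H^j_\dR(G)\otimes_k\widehat{\Orb}_Y[-j]$.} Let $\sigma\colon\spec k\to(Y_0)_\dR$ be the base point. The loop stack of $Y_0$ is a unipotent tower over $G$, so $\sigma^*\sigma_*k$ computes $H^*_\dR(G)$.

Suppose that $N\in\D((Y_0)_\dR)$ and that $\sigma^*N$ lies in degrees $\geq j$. By descent along $\sigma$, the group $H^j((Y_0)_\dR,N)$ is the equalizer of two maps
\[
H^j(\sigma^*N)\rightrightarrows H^j(\sigma^*N)\otimes H^0_\dR(G).
\]
Both are sections of the restriction to $1\in G$, which is an isomorphism because $G$ is connected. So the two maps agree. Hence there is a map $H^j(\sigma^*N)\otimes\Orb[-j]\to N$ whose cone has fiber at $\sigma$ in degrees $>j$. Iterating, we filter $\sigma_*k$ with graded pieces $H^j_\dR(G)\otimes\Orb[-j]$.

Let $\iota\colon Y^\wedge_{Y_0}\to Y$ be the formal completion. By base change, $\iota^*\mathcal{A}$ is the pull-back of $\sigma_*k$ along $Y^\wedge_{Y_0}\to(Y_0)_\dR$. Since $\iota_*\iota^*N=\widehat{N}$, assertion (c) follows from (b).

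Now let $P$ be compact. There is a $c$ such that $\Hom(P,N)=0$ for all $N\in\D^{<-c}(Y)$. For otherwise there would be non-zero maps $P\to N_i$ with $N_i\in\D^{\leq -i}(Y)$ for all $i\geq 0$. By left completeness $\prod N_i=\bigoplus N_i$, and this contradicts compactness. Thus every $\RHom(P,\Orb_Y/t^s)$ lies in degrees $\leq c$, and $\RHom(P,\widehat{\Orb}_Y)$ is bounded above.

Set $\Psi(N)=\RHom(P,N[1/t])=\RHom(P,N)[1/t]$. By (b), the unit factors as $\Orb_Y\to\widehat{\Orb}_Y\to\mathcal{A}$. By (a), it follows that $\Psi(\Orb_Y)\simeq\Psi(\mathcal{A})$ is a direct summand of $\Psi(\widehat{\Orb}_Y)$.

Suppose that $\Psi(\widehat{\Orb}_Y)\neq 0$, and let $d$ be its top degree. Let $h$ be the top degree of $H^*_\dR(G)$. This is the dimension of the reductive quotient of $G$, so $h>0$. By (c),
\[
H^{d+h}\Psi(\mathcal{A})=H^h_\dR(G)\otimes H^d\Psi(\widehat{\Orb}_Y)\neq 0.
\]
This is impossible for a direct summand of a complex with top degree $d$. Hence $\Psi(\widehat{\Orb}_Y)=0$, and so $\Psi(\Orb_Y)=0$.
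\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT:main}]
\eqref{A:nil}$\implies$\eqref{A:cover}: apply Proposition~\ref{P:resolve} to the reduced irreducible components of $X$, and add trivial bundles to make the ranks equal.

\eqref{A:cover}$\implies$\eqref{A:nil}: after a finite extension of $\kappa[[t]]$, an arc in $X$ lifts to $[Y/\GL_N]$ by the valuative criterion, and then to $Y$. By Lemma~\ref{L:torsion}, every evanescent automorphism lies in the Lie algebra of a stabilizer of $Y$. So it is nilpotent.

\eqref{A:nil}$\implies$\eqref{A:prod}: by Lemma~\ref{L:AB6}(1), we may assume that $X$ is classical. Every coherent sheaf is a finite extension of sheaves pushed forward from integral closed substacks of its support. By Lemma~\ref{L:descent} and noetherian induction, we may therefore assume that $X$ is integral and that its proper integral closed substacks have bounded products.

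Let $p\colon\widetilde{X}\to X$ be as in Proposition~\ref{P:resolve}, and let $\pi\colon Y\to\widetilde{X}$ be the frame bundle. By Theorem~\ref{T:safe}, $Y$ has bounded products. Since $\GL_N$ is linearly reductive, $\Orb_{\widetilde{X}}$ is a direct summand of $\pi_*\Orb_Y$. So $\widetilde{X}$ has bounded products by Lemma~\ref{L:descent}. The cone of $\Orb_X\to p_*\Orb_{\widetilde{X}}$ is bounded, coherent and supported on a proper closed subset. A last application of Lemma~\ref{L:descent} shows that $X$ has bounded products.

\eqref{A:prod}$\implies$\eqref{A:dual}$\implies$\eqref{A:cg}: use Lemma~\ref{L:AB6}(2)--(3), and Corollary~\ref{C:dual-cg} for $X_\cl$.

\eqref{A:cg}$\implies$\eqref{A:nil}: by Lemma~\ref{L:torsion}, we may assume that $X$ is classical. Suppose that $x$ is an arc and that a torsion element of $\fg_x$ has a specialization $\xi_0$ that is not nilpotent. Compact generation ascends along affine morphisms, so we may assume that $k=\kappa$.

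View $x$ as a section of $X_R$, and let $Y$ be as in Lemma~\ref{L:neron}. By Lemma~\ref{L:torsion}, applied over $R$, we have $\xi_0\in\Lie G_{y_0}$. So $G_{y_0}$ is not unipotent. The morphism $f\colon Y\to X_R\to X$ is concentrated, so $f^*$ preserves compact objects. By Proposition~\ref{P:nocompact}, the object $f_*\Orb_Y[1/t]$ is right orthogonal to every compact object of $\D(X)$. It is non-zero, since it has non-zero global sections. This contradicts \eqref{A:cg}.

The assertions for bounded $X$ follow from Corollary~\ref{C:dual-cg}, since compactly generated categories are dualizable.
\end{proof}

\begin{remark}\label{R:nonspecial}
Let $H=\spec k[t,u,(1+tu)^{-1}]$ be the smooth group scheme over $\A^1$ for which $1+tu\colon H\to\Gm$ is a homomorphism. Its fiber at $t=0$ is $\Ga$, and its other fibers are $\Gm$. The smooth stack $X=B^2H$ has trivial stabilizers and affine homotopy groups, so condition \eqref{A:nil} holds. Nevertheless, $\D(X)$ is not compactly generated. Indeed, take $k$ algebraically closed, and let $Y$ be the fiber of $B^2H_R\to B^2\mathbb{G}_{m,R}$. Then $Y_K=\spec K$ and $Y_0=B\Gm\times B^2\Ga$, so Proposition~\ref{P:nocompact} applies. The morphism $Y\to X_R$ is a $\Gm$-gerbe, hence concentrated, and we conclude as in the proof above.
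\end{remark}

\section{Moduli stacks of complexes}\label{S:moduli}
It remains to compute the evanescent automorphisms of $\mathcal{M}$. The relation between degenerations of the zero object and cones of endomorphisms is due to Saor\'in and Zimmermann \cite{SZ}.

\begin{proof}[Proof of Theorem~\ref{MT:moduli}]
By \cite[\S3]{TVa}, $X$ is a stack in our sense, with tangent complex $\RHom(E,E)[1]$ at a module $E$. At a geometric point, $\pi_1$ is the group of units of the finite-dimensional algebra $\Hom(E,E)$, and $\pi_i=\Ext^{1-i}(E,E)$ for $i\geq 2$. So $X$ is special. An arc $x$ is a perfect module $E$ over $\Lambda\otimes_kR$, where $R=\kappa[[t]]$, and $\fg_x=\Hom(E,E)$. An element of $\Lie G_{x_0}$ is nilpotent exactly when it is a nilpotent endomorphism of $E_0$. By Theorem~\ref{MT:main}, we must show that \eqref{C:cone} fails if and only if some evanescent automorphism is not nilpotent.

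Suppose that $\cone(\nu)\oplus E'$ is a $\kappa$-point of $X$, where $\nu\colon N\to N$ has non-zero cone. Let $C$ be the cone of $\nu-t$ on $N\otimes_\kappa R$. Since $\nu$ is algebraic over $\kappa$, we have $C[1/t]=0$. As $X$ is open, $E=C\oplus(E'\otimes_\kappa R)$ is an arc in $X$. The projector onto $C$ is a torsion element of $\Hom(E,E)$, and it specializes to a non-zero idempotent.

Conversely, let $E$ be an arc in $X$, and let $\xi\in\Hom(E,E)$ be a torsion element whose specialization is not nilpotent. The torsion ideal of $\Hom(E,E)$ has finite length. So $\xi\kappa[\xi]$ is a finite-dimensional algebra that is not nilpotent, and it contains a non-zero idempotent. The corresponding summand $C\neq 0$ of $E$ is killed by a power of $t$. Hence $C$ has finite-dimensional cohomology over $\kappa$. Since $\Lambda$ is smooth, $C$ is perfect over $\Lambda\otimes_k\kappa$. Finally, $C\otimes_R\kappa=\cone(t\colon C\to C)$ is a summand of $E_0$, and it is non-zero because $t$ is nilpotent on $C$.
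\end{proof}

\appendix
\section{De Rham stacks and formal completions}\label{A:dR}
For a prestack $X$, the de Rham prestack is defined by $X_\dR(T)=X(T_{\mathrm{red}})$. This construction preserves fiber products and covers. The formal completion along a morphism $Y\to X$ is $X^\wedge_Y=Y_\dR\times_{X_\dR}X$. If $Y\to X$ is a smooth morphism of stacks, then $Y\to X^\wedge_Y$ is a cover, by infinitesimal lifting. We use two standard facts about an affine scheme $T$.
\begin{itemize}
\item If $V\to T$ is smooth and affine, then the cohomology of $N\in\D(T^\wedge_V)$ is computed by the de Rham complex. In particular, it has a finite filtration with graded pieces $\RG(V,N|_V\otimes\Omega^i_{V/T})[-i]$ (see \cite{GRcrys}).
\item If $Z\subseteq T$ is closed with quasi-compact complement, then pull-back identifies $\Dsup{Z}(T)$ with $\D(T^\wedge_Z)$, and direct image identifies the latter with the category of complete objects of $\D(T)$ \cite[\S7.1]{GRind}.
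\end{itemize}
In this appendix, stacks are over $k$ or over $k[[t]]$. Note that an atlas of a special stack has safe geometric fibers.

\begin{proposition}\label{P:dR}
Let $f\colon Y\to X$ be a smooth morphism of classical stacks.
\begin{enumerate}
\item If $f$ is a unipotent tower, then $f_\dR^*$ is fully faithful after every base change.
\item If the geometric fibers of $f$ are safe, then $f_\dR$ is concentrated.
\item Assume that $X$ is safe and that $f$ is an atlas, and let $I$ be the fiber of $\Orb\to f_{\dR*}\Orb$. Then $I^{\otimes m}\to\Orb$ is zero in $\D(X_\dR)$ for some $m$.
\end{enumerate}
\end{proposition}
\begin{proof}
The conclusion of (1) is stable under composition and base change, and it is local on the target. It holds for $\Ga\to\spec k$ by the Poincar\'e lemma. If it holds for $B^i\Ga\to\spec k$, then it holds for $\spec k\to B^{i+1}\Ga$. It then holds for $B^{i+1}\Ga\to\spec k$, since the composition of the last two maps is the identity. This proves (1).

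Write $(2)_n$ for assertion (2) with $f$ $n$-geometric, and $(3)_n$ for assertion (3) with $X$ $n$-geometric. For $(2)_{-1}$, let $T\to X_\dR$ be a morphism with $T$ affine. The smooth affine $T_{\mathrm{red}}$-scheme $Y\times_XT_{\mathrm{red}}$ lifts to a smooth affine $T$-scheme $V$. Then $Y_\dR\times_{X_\dR}T=T^\wedge_V$, and the de Rham complex gives the claim.

$(2)_{n-1}\implies(3)_n$: the morphism $f_\dR$ is concentrated, so the formation of $I$ commutes with base change. Let $Z\subseteq X$ be closed. Suppose that $I^{\otimes a}\to\Orb$ vanishes on $(X\setminus Z)_\dR$ and that $I^{\otimes b}\to\Orb$ vanishes on $Z_\dR$. The first map factors through the local cohomology object $\Gamma_Z\Orb$. The map $I^{\otimes b}\otimes\Gamma_Z\Orb\to\Gamma_Z\Orb$ is zero, because restriction identifies $\Dsup{Z}(X_\dR)$ with $\D(Z_\dR)$. Hence $I^{\otimes(a+b)}\to\Orb$ is zero.

By noetherian induction, we may thus assume that $X$ lies over a field and is as in Lemma~\ref{L:gerbe}, and that $\sigma\colon S\to X$ factors through $f$. Now $\sigma$ is the composition of the unipotent tower $S\to X_S\times_{B_SG}B_SG^0$ and a finite \'etale cover. By (1) and the trace, $\Orb\to\sigma_{\dR*}\Orb$ has a retraction. Hence so has $\Orb\to f_{\dR*}\Orb$, and $I\to\Orb$ is zero.

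$(2)_{n-1}$ and $(3)_n\implies(2)_n$: we may assume that $X$ is affine, so that $Y$ is safe and $n$-geometric. Let $p\colon V\to Y$ be an atlas. Then $p_\dR$ and $(fp)_\dR$ are concentrated. Let $I$ now be the fiber of $\Orb\to p_{\dR*}\Orb$; it is bounded above. By $(3)_n$, the structure sheaf of $Y_\dR$ is a direct summand of a finite extension of objects $p_{\dR*}p_\dR^*I^{\otimes j}$. This persists after base change to an affine $T\to X_\dR$. By the projection formula, the functor $\RG(Y_\dR\times_{X_\dR}T,-)$ is a direct summand of a finite extension of the functors
\[
\RG\bigl(V_\dR\times_{X_\dR}T,\,p_\dR^*(I^{\otimes j}\otimes-)\bigr).
\]
These preserve coproducts and satisfy the required bound uniformly in $T$.
\end{proof}

\begin{proposition}\label{P:formal}
Let $U\to X$ be a morphism of smooth stacks with $U$ affine, and let $e\colon U\to X^\wedge_U$ be the induced morphism. Then $e^*$ is conservative and preserves limits.
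\end{proposition}
\begin{proof}
First suppose that $X$ is affine and that $U\to X$ is a closed immersion. Then $\D(X^\wedge_U)$ is the category of complete modules, which is closed under limits in $\D(X)$. The functor $e^*$ is given by tensoring with the perfect complex $\Orb_U$. So it preserves limits, and it is conservative by derived Nakayama.

In general, let $U'\to U$ be an affine \'etale cover with \v{C}ech nerve $U'_\bullet$. Then $X^\wedge_{U'_\bullet}$ is the \v{C}ech nerve of an affine cover of $X^\wedge_U$, and its pull-back to $U$ is $U'_\bullet$. By Lemma~\ref{L:glue}, it suffices to treat each $U'_j$. So we may assume that $U\to X$ lifts to an atlas. Taking the graph of the lift, we factor $U\to X$ as a closed immersion $U\to V$ of affine schemes followed by a smooth morphism $V\to X$.

Let $V_\bullet$ be the \v{C}ech nerve of $V\to X$. Then $V^\wedge_U\to X^\wedge_U$ is a cover with \v{C}ech nerve $(V_\bullet)^\wedge_U$. If $X$ is affine, then the maps $U\to V_j$ are closed immersions of smooth affine schemes. If $X$ is $n$-geometric with $n\geq 0$, then the $V_j$ are smooth and $(n-1)$-geometric. By induction, every functor $\D((V_j)^\wedge_U)\to\D(U)$ is conservative and preserves limits. It follows that the transition functors in $\D(X^\wedge_U)=\varprojlim_j\D((V_j)^\wedge_U)$ preserve limits. Limits are therefore computed termwise, and the result follows.
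\end{proof}

\end{document}
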